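\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tl}{\log\log\log}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1}:}

\begin{document}
\title{Distributed Maximal Independent Set Below $\log\Delta$:\\ Tight Bounds for Trees and Graphs of Small Codegree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
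Ghaffari's algorithm [SODA'16], with later improvements to its last phase, computes a Maximal Independent Set (MIS) in $O(\log\Delta)+\poly(\log\log n)$ rounds of the $\mathsf{LOCAL}$ model, where $\Delta$ is the maximum degree. We give a randomized algorithm with complexity
\[
O\Big(\frac{\log\Delta}{\tl\Delta}+\log\kappa\Big)+\poly(\log\log n),
\]
where $\kappa\le\Delta$ bounds the number of common neighbors of two nodes. This is never worse, and it improves the leading term whenever $\kappa=\Delta^{o(1)}$. The best previous speed-up, due to Khoury and Schild (2025), was a factor of $\log\log^*\Delta$ and required girth at least $7$.

\smallskip
We also prove that the triple logarithm is the right answer. MIS requires $\Omega(\log\Delta/\tl\Delta)$ rounds even on trees, when $n$ is large enough. The $\log\kappa$ term is necessary by a known lower bound for matching.

\smallskip
In particular, the randomized complexity of MIS on $n$-node trees is $\Theta\big(\sqrt{\log n/\tl n}\big)$. Both bounds are new, and together they settle a problem of Barenboim and Elkin.
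\end{abstract}

\section{Introduction and Related Work}
How far must a node look to decide whether it belongs to a Maximal Independent Set (MIS)? Luby~\cite{Lub86} and Alon, Babai and Itai~\cite{ABI86} showed that $O(\log n)$ hops suffice. Barenboim, Elkin, Pettie and Schneider~\cite{BEPS16} moved most of the cost from $n$ to the maximum degree $\Delta$, and Ghaffari~\cite{Gha16} then obtained $O(\log\Delta)+2^{O(\sqrt{\log\log n})}$ rounds. The additive term has since become $\poly(\log\log n)$~\cite{RG20,GHMN26}. This paper is about the leading term.

We use the $\mathsf{LOCAL}$ model. The network is an $n$-node graph, and in each synchronous round every node may send an arbitrary message to each neighbor. Nodes have private random bits and distinct identifiers from $\{1,\dots,n^3\}$, and initially know the identifiers of their neighbors. The \emph{codegree} of a graph is the largest number of common neighbors of two distinct nodes. Nodes know $n$, a bound $\Delta$ on the degrees, and a bound $\kappa$ on the codegree, with $1\le\kappa\le\Delta$. \emph{With high probability} (w.h.p.) means with probability at least $1-1/n$. We write $\log$ for $\log_2$, and iterated logarithms in denominators are taken to be at least $1$.

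\subsection{The Dependency on the Degree}
The $\log\Delta$ term cannot be improved for all graphs. Strengthening the bound of Kuhn, Moscibroda and Wattenhofer~\cite{KMW16}, Khoury and Schild~\cite{KS25b} proved that maximal matching needs $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ rounds on trees, and so MIS needs as many on their line graphs. More recently, they proved an $\Omega(\log n/\log\log n)$ lower bound for MIS, on graphs built from large cliques~\cite{KS26}.

In both families, neighborhoods overlap heavily. Without such overlaps one can do slightly better: on graphs of girth at least $7$, there is an algorithm with complexity $O(\log\Delta/\log\log^*\Delta)+\poly(\log\log n)$~\cite{KS25a}. This leads to the following question.

\begin{mdframed}
\textbf{Degree Question}: How much of the $\log\Delta$ cost of MIS is caused by large degrees, and how much by overlapping neighborhoods?
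\end{mdframed}

Our algorithm charges the two separately.

\begin{theorem}\label{thm:upper}
There is a randomized distributed algorithm that, on any graph with maximum degree at most $\Delta$ and codegree at most $\kappa$, computes an MIS w.h.p.\ in
\[
O\Big(\frac{\log\Delta}{\tl\Delta}+\log\kappa\Big)+\poly(\log\log n)
\]
rounds.
\end{theorem}

Taking $\kappa=\Delta$ gives back the known bound for general graphs. Graphs of girth at least $5$ have $\kappa=1$, so the theorem improves both the running time and the hypothesis of~\cite{KS25a}. The additive term is inherited from the known algorithm, which we call as a black box.

\subsection{A Matching Lower Bound}
The best previous randomized lower bound for trees is
$\Omega\big(\min\big\{\frac{\log\Delta}{\log\log\Delta},\sqrt{\frac{\log n}{\log\log n}}\big\}\big)$,
due to Balliu, Ghaffari, Kuhn and Olivetti~\cite{BGKO22}. It is natural to hope that Theorem~\ref{thm:upper} can be improved to meet it. We show that it cannot.

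\begin{theorem}\label{thm:lower}
Let $\Delta$ and $n$ exceed a sufficiently large constant. Any randomized algorithm that computes an MIS with probability at least $1/2$ on every $n$-node tree of maximum degree at most $\Delta$ needs
\[
\Omega\bigg(\min\bigg\{\frac{\log\Delta}{\tl\Delta},\ \sqrt{\frac{\log n}{\tl n}}\bigg\}\bigg)
\]
rounds.
\end{theorem}

The line graph of a tree of maximum degree $\kappa/2$ has degree and codegree at most $\kappa$. Hence, for all $\kappa\le\Delta\le2^{\sqrt{\log n}}$, Theorem~\ref{thm:lower} and~\cite{KS25b} give a lower bound of $\Omega(\log\Delta/\tl\Delta+\log\kappa)$. In this range, Theorem~\ref{thm:upper} is therefore optimal in both parameters, up to its additive term.

For trees there is no gap at all. Barenboim and Elkin~\cite[Problem 11.15]{BE13} asked for the randomized complexity of MIS on trees and conjectured that it is $\Theta(\sqrt{\log n})$. Khoury and Schild~\cite{KS25a} refuted this with an $O(\sqrt{\log n/\log\log^*n})$-round algorithm. We determine the answer.

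\begin{corollary}\label{cor:trees}
The randomized complexity of MIS on $n$-node trees is $\Theta\big(\sqrt{\log n/\tl n}\big)$.
\end{corollary}

\subsection{Other Implications}
Theorem~\ref{thm:upper} has the following further consequences. The first is immediate, and the others are proved in Section~\ref{sec:global}.
\begin{enumerate}
\item[(C1)] MIS takes $o(\log n)$ rounds on all graphs of codegree $n^{o(1)}$. For every fixed $t$, it takes $O(\log n/\tl n)$ rounds on $K_{2,t}$-free graphs. Triangles and other short cycles are allowed.
\item[(C2)] On the random graph $G(n,p)$, MIS takes $O(\sqrt{\log n/\tl n})$ rounds with probability $1-o(1)$. This improves the $O(\sqrt{\log n})$ bound of~\cite{Gha16}.
\item[(C3)] For any given $\eps$, each particular node can decide with probability at least $1-\eps$ within $O(\log\Delta/\tl\Delta+\log\kappa)+\poly(\log\log1/\eps)$ rounds. Unlike the $O(\log\deg(v)+\log1/\eps)$ \emph{local complexity} of~\cite{Gha16}, this bound involves the maximum degree.
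\end{enumerate}

\section{Warm Up: Regular Graphs of Large Girth}\label{sec:warm}
This section is informal. It explains our main algorithmic step on a $\Delta$-regular graph of large girth, where we want to remove each node with probability very close to $1$ in few rounds.

\subsection{Take 1: One Layer per Round}
Let each node try to join the MIS with probability $1/\Delta$, and call this a \emph{layer}. A layer removes a constant fraction of the nodes. To keep this rate, the $a$-th layer must ignore nodes blocked by earlier layers and sample the rest with probability about $e^{a}/\Delta$. After $\theta$ layers, which we call a \emph{batch}, a node survives with probability $e^{-\Omega(\theta)}$. This is the usual semi-random method~\cite{Rod85}, and it takes $\theta$ rounds.

\subsection{Take 2: One Batch per Round}
The samples of a whole batch can be drawn at once, before we know which of them will join. Each node has about $e^\theta$ sampled neighbors. A second batch need not wait for the outcome of the first: it can avoid \emph{all} samples of the first batch, if it compensates by sampling $\exp(e^\theta)$ times more often. Continuing in this way, we place $\theta$ mutually non-adjacent batches in $\theta$ rounds. Another $\theta$ rounds resolve all of them in parallel. Thus $O(\theta)$ rounds do the work of $\theta^2$ layers. The sampling rates grow by about $\exp(\theta e^\theta)$, which is affordable for $\theta$ of order $\log\log\Delta$.

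On irregular graphs we must also search for the right sampling rates. Changing them by a factor $K$ per round speeds up the search by $\log K$, but wastes a $\poly(K)$ factor in the removal rate~\cite{BCGS17}. Batches pay for this waste as long as $\poly(K)\le\theta$. The resulting speed-up is $\log\theta\approx\tl\Delta$.

\section{The New Algorithm and Its Analysis}\label{sec:alg}
We may assume that $\Delta$ exceeds a large constant. Set
\[
K=\Big\lfloor\big(\tfrac14\ln\ln\Delta\big)^{1/3}\Big\rfloor,\qquad
\theta=K^3,\qquad L=2^{\sqrt{\log\Delta}},\qquad b=\lceil3\log n\rceil,\qquad p^*=\frac1{\kappa bL},
\]
and let $T$ be the least multiple of $\theta$ that is at least $100\lceil\log_K\Delta\rceil$. Then $T=O(\log\Delta/\tl\Delta)$.

\paragraph{The Intuition}
We keep the desire-levels and golden rounds of~\cite{Gha16}, with the factor-$K$ updates of~\cite{BCGS17}. The overall plan is that of~\cite{KS25a}: combine such updates with a routine that removes nodes unusually fast, cap the desire-levels, and finish the rest in two parts. The new element is the routine of Section~\ref{sec:warm}. Each phase first plans $\theta$ updates of the desire-levels without removing any node, and then executes one batch for each update.

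\begin{mdframed}
\paragraph{The Algorithm}
Each node starts with desire-level $p^*K^{-\lceil\log_K\Delta\rceil}$. There are $T/\theta$ phases. In each phase, $N(v)$ refers to the nodes remaining at its start, and desire-levels carry over from the previous phase.

\smallskip\noindent\textbf{1. Plan.} For \emph{steps} $j=1,\dots,\theta$, let $p_j(v)$ be the current desire-level of $v$, and let $d_j(v)=\sum_{u\in N(v)}p_j(u)$. Node $v$ is \emph{saturated} if $\sum_{i<j}r_i(v)>\theta^2$. It is \emph{open} if it is not saturated and $d_j(v)\le\theta$, and \emph{closed} otherwise. Put
\[
q_j(v)=\begin{cases}p_j(v)&\text{if open},\\0&\text{if closed},\end{cases}
\qquad
p_{j+1}(v)=\begin{cases}\min\{Kp_j(v),p^*\}&\text{if open},\\p_j(v)/K&\text{if closed},\end{cases}
\]
and $r_j(v)=\sum_{u\in N(v)}q_j(u)$.

\smallskip\noindent\textbf{2. Sample.} A \emph{layer} is a pair $(j,a)\in\{1,\dots,\theta\}^2$. Layers are ordered lexicographically. Let
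\[
A_{j,a}(v)=\frac{a-1}{\theta}\,r_j(v),\qquad
B_j(v)=\sum_{u\in N(v)}\ \sum_{i<j}\ \sum_{a=1}^{\theta}\frac{q_i(u)}{\theta}\,e^{A_{i,a}(u)}.
\]
In each layer $(j,a)$, node $v$ independently creates a Poisson number of \emph{tokens}, with mean
\[
\mu(v,j,a)=\frac{q_j(v)}{\theta}\,e^{A_{j,a}(v)+B_j(v)}.
\]

\noindent\textbf{3. Resolve.} A token of $v$ in layer $(j,a)$ is
\begin{itemize}[nosep]
\item \emph{kept} if no neighbor has a kept token in a step $i<j$;
\item \emph{active} if it is kept and no neighbor has an active token in a layer $(j,a')$ with $a'<a$;
\item \emph{winning} if it is active and no neighbor has an active token in layer $(j,a)$.
\end{itemize}
Nodes with a winning token join the MIS. They and their neighbors are removed.
\end{mdframed}

Two adjacent nodes cannot both have winning tokens: the three rules exclude, in turn, tokens of different steps, of different layers in one step, and of the same layer. A phase takes $O(\theta)$ rounds. Indeed, planning takes $O(1)$ rounds per step, the kept tokens are found in one round per value of $j$, and the active tokens are found in one round per value of $a$, for all $j$ simultaneously. The whole algorithm thus takes $O(T)$ rounds.

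\paragraph{The Analysis}
Call step $j$ \emph{golden} for $v$ if $v$ is saturated or $r_j(v)\ge K$. A node that remains at the end is \emph{cool} if fewer than $T/100$ of its $T$ steps were golden, and \emph{hot} otherwise.

\begin{theorem}\label{thm:reduce}
The cool nodes induce a graph of maximum degree at most $2\theta/p^*$. With probability at least $1-n^{-2}$, the hot nodes induce a graph of maximum degree less than $b$.
\end{theorem}

The first claim is deterministic.

\begin{lemma}\label{lem:cool}
Every cool node has at most $2\theta/p^*$ cool neighbors.
\end{lemma}
\begin{proof}
Let $v$ be cool, and track the potential $\max\{0,\frac12+\log_K(d_j(v)/\theta)\}$. It starts at $0$, since initially $d_j(v)\le1$. Removing nodes cannot raise it, and any step raises it by at most $1$. In a step that is not golden,
\[
d_{j+1}(v)\le Kr_j(v)+\frac{d_j(v)}K\le\frac{\theta+d_j(v)}K\le\frac{\max\{\theta,d_j(v)\}}{\sqrt K}.
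\]
If $v$ is open in such a step, the potential becomes $0$. If $v$ is closed, then $d_j(v)>\theta$ and the potential drops by at least $1/2$. So the closed steps that are not golden number at most twice the golden steps, and $v$ is closed in fewer than $3T/100$ steps in total.

The nonnegative integer $\log_K(p^*/p_j(v))$ starts at no more than $T/100$. It rises by one in each closed step, and falls by one in each open step in which it is positive. Hence there are at most $4T/100$ open steps of the latter kind. In at least $93T/100$ steps, therefore, $v$ is open and has desire-level $p^*$.

Any two cool nodes share at least $T/2$ such steps. Summing $d_j(v)$ over the steps in which $v$ is open gives at most $\theta T$, and each cool neighbor contributes at least $p^*T/2$ to this sum.
\end{proof}

We next show that golden steps remove nodes. Fix the state at the start of a phase, which determines its plan. A \emph{slot} is a pair consisting of a node and a layer. We first analyze an idealized process in which cycles play no role.

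Given a node $v$ and a set $Z$ of slots at its neighbors, define the \emph{ideal tree} as follows. Its root is at $v$ and has \emph{query set} $Z$. For each slot in its query set, each tree vertex gets a fresh, independent Poisson number of children, with the mean $\mu$ of that slot. These children are tokens in that slot. The query set of a token at node $y$ consists of all slots at neighbors of $y$ in earlier layers. For children of the root, it also includes the slots at neighbors of $y$ in the token's own layer. We apply the resolution rules with the children of a token in place of the tokens of its neighbors.

\begin{lemma}\label{lem:ideal}
Let $\lambda=\sum_{(y,j,a)\in Z}q_j(y)/\theta$. In the ideal tree, the probability that no child of the root is winning is at most $e^{-\lambda/e}$. If $\lambda\le\theta^2$, the expected size of the tree is $L^{o(1)}$ as $\Delta\to\infty$.
\end{lemma}
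\begin{proof}
We claim that a token in slot $(y,j,a)$ is kept with probability $e^{-B_j(y)}$ and active with probability $e^{-B_j(y)-A_{j,a}(y)}$. Assume this for all earlier layers. By Poisson thinning, the number of kept children in an earlier slot $(u,i,a')$ is Poisson with mean $q_i(u)e^{A_{i,a'}(u)}/\theta$, and the number of active ones is Poisson with mean $q_i(u)/\theta$. So the token has a Poisson number of kept children in earlier steps, with mean $B_j(y)$. Independently, it has a Poisson number of active children in earlier layers of step $j$, with mean $A_{j,a}(y)$. The claim follows.

A child of the root in slot $(y,j,a)$ also has, independently, a Poisson number of active children in its own layer. The mean is $r_j(y)/\theta\le1$, because $y$ is open in step $j$. Thus the number of winning children of the root is Poisson with mean at least $\lambda/e$.

For the size bound, put $\Lambda=\exp(\theta+\theta^2e^\theta)$. If $y$ is open in step $j$, then $A_{j,a}(y)\le\theta$ and $B_j(y)\le e^\theta\sum_{i<j}r_i(y)\le e^\theta\theta^2$. Therefore
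\begin{equation}\label{eq:mu}
\mu(y,j,a)\le\Lambda\,q_j(y)/\theta\qquad\text{for every slot.}
\end{equation}
An open node also has $\sum_{i\le j}r_i(y)\le2\theta^2$, so every query set has total mean at most $2\Lambda\theta^2$. The depth is at most $\theta^2+1$. The expected size is thus $\exp(O(\theta^4e^\theta))$, which is $L^{o(1)}$ since $e^\theta\le(\ln\Delta)^{1/4}$.
\end{proof}

The next lemma is the only place where the codegree is used. It treats several nodes at once, which will spare us a shattering argument.

\begin{lemma}\label{lem:joint}
Let $g(v)$ be the number of golden steps of $v$ in the phase. For every set $S$ of at most $b$ remaining nodes, the probability that all of $S$ survives the phase is at most $\exp\big(-\frac K4\sum_{v\in S}g(v)\big)$.
\end{lemma}
\begin{proof}
We may discard from $S$ the nodes with $g(v)=0$. For the others, $\sum_jr_j(v)\ge Kg(v)$. This is clear if $v$ is never saturated, and otherwise the sum exceeds $\theta^2\ge Kg(v)$. So we can choose a set $Z_v$ of slots at neighbors of $v$ whose value $\lambda$ lies in $[Kg(v),Kg(v)+1]$; in particular $\lambda\le\theta^2$. By~\eqref{eq:mu}, the slots of any one node have total mean at most
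\[
\mu^*=\Lambda\theta p^*=L^{-1+o(1)}/(\kappa b).
\]

\emph{The exploration.} We reveal tokens gradually and maintain a set $W$ of \emph{marked} nodes. Every revealed token will lie at a marked node. First mark all of $S$ and reveal all its slots. Then, for each $v\in S$ that has no token, in turn, generate the ideal tree of $(v,Z_v)$ as follows.

Expand the tree vertices one at a time. To expand a vertex at node $y$, go through its query set slot by slot. Call a neighbor $x$ of $y$ \emph{clean} if it is currently unmarked and has no marked neighbor other than $y$.
\begin{itemize}[nosep]
\item If the slot is at a clean node, reveal it and use its real content in the ideal tree. Mark the node if there is a token. Abort if there are two or more.
\item Otherwise, draw the ideal content afresh, and abort if it is nonempty. If the real slot has not yet been revealed, reveal it too; if it contains a token, mark its node and abort.
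\end{itemize}
Also abort if the tree exceeds $M=L^{1/4}$ vertices. After an abort, complete the ideal tree with fresh randomness and move on to the next node of $S$.

Only marked nodes are expanded, each at most once. So a slot that is processed at a clean node has not been revealed before. Consequently, each ideal tree has the correct distribution, conditioned on all earlier explorations.

\emph{Aborts are rare.} We always have $|W|\le b(M+2)$. During one expansion, at most $(\kappa+1)|W|$ neighbors of $y$ are not clean, because $y$ has at most $\kappa$ common neighbors with any other marked node. The second rule therefore causes an abort with probability at most
\[
2M(\kappa+1)\,b(M+2)\,\mu^*=L^{-1/2+o(1)}.
\]
The first rule does so with probability at most $M\cdot2\Lambda\theta^2\mu^*=L^{-3/4+o(1)}$. By Lemma~\ref{lem:ideal} and Markov's inequality, the size limit does so with probability at most $L^{-1/4+o(1)}$. These bounds hold conditioned on all earlier explorations.

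\emph{Without an abort, the tree is faithful.} We claim that the children of every non-root vertex, say at node $y$, are exactly the real tokens in its query set. By construction, the only possible exception is a token revealed before this expansion began. Such a token lies at a marked neighbor of $y$. Now $y$ was clean when it was marked, and so was every node marked between then and its expansion. Hence its only marked neighbor at that point is the node of its parent. If the parent is the root, that node has no token. Otherwise its only revealed token is the parent itself, whose layer is outside the query set. This proves the claim.

By induction on the layers, the tokens of the tree are kept or active exactly when they are so in the real process, and likewise for winning children of the root. If such a child is winning, then $v$ is removed.

\emph{Conclusion.} Each $v\in S$ has a token with probability at most $\mu^*$, independently of the others. If it has none, it survives only if its exploration aborts or its ideal tree has no winning child of the root. Multiplying the conditional bounds, all of $S$ survives with probability at most
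\[
\prod_{v\in S}\big(e^{-Kg(v)/e}+L^{-1/5}\big).
\]
Since $K\le Kg(v)\le\theta^2$ and $L^{-1/5}\le e^{-\theta^2}$, each factor is at most $e^{-Kg(v)/4}$ for large $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
The first claim is Lemma~\ref{lem:cool}. For the second, fix a set $S$ of $b$ nodes, and let $G$ be their total number of golden steps so far. By Lemma~\ref{lem:joint}, the quantity $\one\{\text{all of }S\text{ remains}\}\,e^{KG/4}$ is a supermartingale over the phases. Thus all nodes of $S$ end up hot with probability at most
\[
e^{-KbT/400}\le\Delta^{-bK/(4\ln K)}\le\Delta^{-2b}.
\]
At most $n\Delta^b$ sets of size $b$ lie inside a neighborhood, and $n\Delta^{-b}\le n^{-2}$.
\end{proof}

\section{Improved Global Complexity}\label{sec:global}
We now combine Theorem~\ref{thm:reduce} with two known results. In both, the failure probability can be made $n^{-c}$ for any constant $c$.

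\begin{fact}[\cite{Gha16,RG20}]\label{fact:mis}
On graphs with at most $n$ nodes and maximum degree at most $\Delta'$, an MIS can be computed w.h.p.\ in $O(\log\Delta')+\poly(\log\log n)$ rounds.
\end{fact}
\noindent See~\cite{GHMN26} for a corrected analysis of the shattering step behind this fact.

\begin{fact}[\cite{BEPS16}]\label{fact:arb}
There is a constant $C$ such that, on $n$-node forests and for any $t\ge\log^Cn$, one can compute in $O(\log_tn)$ rounds an independent set whose removal, together with its neighbors, w.h.p.\ leaves maximum degree $O(t)$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run the algorithm of Section~\ref{sec:alg}. Apply Fact~\ref{fact:mis} to the cool nodes, with $\Delta'=2\theta/p^*$. Then apply it to the hot nodes that still have no neighbor in the set, with $\Delta'=b$. The result is an MIS w.h.p. Since $\log(2\theta/p^*)=O(\log\kappa+\sqrt{\log\Delta}+\log\log n)$, the running time is as claimed.
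\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:trees}]
Let $t=2^{\sqrt{\log n\cdot\tl n}}$. Apply Fact~\ref{fact:arb}, and then Theorem~\ref{thm:upper} with $\Delta=O(t)$ and $\kappa=1$. Each takes $O(\sqrt{\log n/\tl n})$ rounds. The lower bound is Theorem~\ref{thm:lower}.
\end{proof}

For (C2), use the same $t$. If $np\ge t$, then with probability $1-o(1)$ the graph is connected and has diameter $O(\log_tn)$~\cite{CL01}, so every node can learn all of it. If $np<t$, then with probability $1-o(1)$ all degrees are at most $2t$ and the codegree is at most $2$, so Theorem~\ref{thm:upper} applies.

For (C3), choose $N$ with $\log N\approx C(\log\Delta+\log1/\eps)^3$, for a large constant $C$. Run Theorem~\ref{thm:upper} with $N$ in place of $n$ and with random identifiers from $\{1,\dots,N^3\}$. Then discard all selected nodes that have a selected neighbor. The running time $t$ is as claimed and satisfies $\Delta^{t+4}\le N$. So the $(t+3)$-hop neighborhood of a node $v$, padded with isolated nodes, is a legal $N$-node input unless identifiers collide. Hence $v$ is in or adjacent to the resulting independent set, except with probability $2/N\le\eps$. Any MIS algorithm can then finish the undecided nodes.

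\section{The Lower Bound}\label{sec:lower}
The notation of this section is independent of Section~\ref{sec:alg}. Throughout, $\Delta$ is sufficiently large.

\paragraph{The Intuition}
We build a tree with $k$ types of nodes, in which it takes about $i$ rounds to recognize type $i$. A node of the last type cannot recognize itself in time. It therefore rarely joins the MIS and must be dominated by a neighbor. Let the \emph{mass} of a type be its selection probability times its degree within the type. The expected number of selected neighbors of our node is about the total mass divided by a parameter $\beta$.

An argument of this kind, in the tradition of~\cite{KMW16,BGKO22}, would ordinarily need $\beta=\poly(\log\Delta)$, which limits $k$ to $O(\log\Delta/\log\log\Delta)$. We can afford $\beta=\poly(\log\log\Delta)$ because mass takes time to build. A type gains only $O(\log\log\Delta)$ mass per round, and once a type has gained mass, much earlier types can gain little more.

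We prove these two statements with entropy inequalities. This approach goes back to work on factors of i.i.d.\ processes; see~\cite{BGH19}. The first statement, Lemma~\ref{lem:same}, is a counterpart for plain trees of the occupancy theorem that Khoury and Schild~\cite{KS26} proved for trees of cliques. Like theirs, our proof divides information among the branches of a node, and it sorts outputs by the radius at which they become predictable.

\subsection{The Tree}
Set
\[
s=\ln\Delta,\qquad\ell=\lceil\ln s\rceil,\qquad\beta=\ell^2,\qquad
k=\Big\lfloor\frac{\ln\Delta}{4\ln\beta}\Big\rfloor,\qquad
D_i=2k\lceil\sqrt\Delta\,\rceil\,\beta^{k-i}\quad(1\le i\le k).
\]
Note that $k=\Theta(\log\Delta/\tl\Delta)$. Let $\mathcal T$ be the infinite tree in which each node has a type in $\{1,\dots,k\}$, and each node of type $i$ has exactly $d_{ij}$ neighbors of type $j$, where
\[
d_{ij}=\begin{cases}
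D_j/\beta=D_{j+1}&\text{if }j\le i-2,\\
0&\text{if }|j-i|=1,\\
D_i/(2k)&\text{if }j\ge i+2,
\end{cases}
\qquad\qquad
d_{ii}=\sum_{j\ge i}D_j-\sum_{j\ge i+2}d_{ij}.
\]
This tree exists because $d_{ij}>0$ exactly when $d_{ji}>0$. Every nonzero $d_{ij}$ is at least $\sqrt\Delta$, and $d_{ii}\ge D_i/2$. All types $i\ge2$ have the same degree $\sum_{j\ge2}D_j$, and all degrees are at most $2D_1\le\Delta$. Any directed edge can be mapped to any other with the same pair of types by a type-preserving automorphism. We refer to this as \emph{symmetry}.

Give the nodes independent, identically distributed labels. Let $I$ be an independent set such that whether $v\in I$ is a fixed function of the isomorphism class of the labeled ball of radius $k-2$ around $v$. This function does not see the types.

\begin{proposition}\label{prop:fail}
A node of type $k$ is neither in $I$ nor adjacent to $I$ with probability at least $\Delta^{-1/10}$.
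\end{proposition}

Let $I_v=\one\{v\in I\}$, and let $\rho_i$ be its mean for a node $v$ of type $i$.

\begin{lemma}\label{lem:indist}
$\rho_k=\rho_{k-1}$.
\end{lemma}
\begin{proof}
Call two types \emph{$r$-equivalent} if they are equal or both exceed $r$. For $r\ge1$, nodes of $r$-equivalent types have equally many neighbors in each class of $(r-1)$-equivalence. Indeed, if both types exceed $r$, then both nodes have $D_{j+1}$ neighbors of each type $j\le r-1$, and their degrees are equal.

We can thus build an isomorphism between their radius-$r$ balls outwards, matching nodes at depth $h$ to nodes of $(r-h)$-equivalent type. When we match the children of two matched nodes, their parents lie in the same class and can be left out. Now take $r=k-2$.
\end{proof}

\subsection{Avoiding Conflicts Costs Entropy}
Let $\F_r(v)$ be the $\sigma$-algebra generated by the labels within distance $r$ of $v$, with $\F_{-1}(v)$ trivial. A \emph{local variable} is a family $(X_v)$ of $[0,1]$-valued random variables, each depending on finitely many labels, that commutes with type-preserving automorphisms. We write $X_v^r=\E[X_v\mid\F_r(v)]$.

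For a bounded random variable $Z\ge0$ with $Z'=\E[Z\mid\F]$, let
\[
\Ent(Z\mid\F)=\E[Z\ln Z]-\E[Z'\ln Z']\ \ge0.
\]
Abbreviate $\Ent_r(X_v)=\Ent(X_v\mid\F_r(v))$ and $\Ent=\Ent_{-1}$. We use three standard properties.
\begin{itemize}
\item[(E1)] $\Ent(cZ\mid\F)=c\Ent(Z\mid\F)$ for constants $c>0$, and $\Ent(X_v^{r'}\mid\F_r(v))=\Ent_r(X_v)-\Ent_{r'}(X_v)$ for $r\le r'$. In particular, $\Ent_r(X_v)$ does not increase with $r$.
\item[(E2)] If $\F_r(u)\subseteq\mathcal G_v\subseteq\F_{r+1}(v)$ for each neighbor $v$ of $u$, then
\[
\sum_{v\in N(u)}\Ent\big(\E[Z\mid\mathcal G_v]\ \big|\ \F_r(u)\big)\le\Ent(Z\mid\F_r(u)).
\]
\item[(E3)] If $X_v$ has mean $x$, then $\Ent(X_v)\le x\ln(1/x)\le4sx+\Delta^{-4}$. If $x\ge\Delta^{-2}$, then $\Ent(X_v)\le2sx$.
\end{itemize}
For (E2), note that the algebras $\F_{r+1}(v)$ add disjoint sets of labels to $\F_r(u)$. The inequality then says that relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals.

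The following lemma is our main tool. It shows that conflicts which look likely at radius $r$ can only be avoided by spending entropy beyond that radius.

\begin{lemma}\label{lem:conflict}
Let $X$ and $Y$ be local variables, let $u$ have type $i$, and let $J$ be a set of types with $d_{ij}>0$. Let $N_J$ be the set of neighbors of $u$ with type in $J$, and let $v_j$ be any node of type $j$. For every $r\ge-1$,
\[
\sum_{v\in N_J}\E[X_u^rY_v]\ \le\ 4\sum_{v\in N_J}\E[X_uY_v]+41\Ent_r(X_u)+41\sum_{j\in J}\frac{d_{ij}}{d_{ji}}\Ent_{r+1}(Y_{v_j}).
\]
\end{lemma}
\begin{proof}
Let $\Gamma(a,b)=(a+a^2)(b+b^2)$, so that $ab\le\Gamma(a,b)\le4ab$ on $[0,1]^2$. The function $\Gamma(a,b)+41a\ln a$ is convex on this square. Indeed, its pure second derivatives are at least $41/a$ and $2a$, and its mixed derivative is $(1+2a)(1+2b)\le9<\sqrt{82}$. Likewise, $\Gamma(a,b)+41b\ln b$ is convex.

Fix $v\in N_J$ and consider the increasing sequence
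\[
\mathcal H_0=\F_r(u)\ \subseteq\ \mathcal H_1=\F_{r+1}(v)\ \subseteq\ \mathcal H_2=\F_{r+2}(u)\ \subseteq\ \cdots.
\]
Put $a_t=\E[X_u\mid\mathcal H_t]$ and $b_t=\E[Y_v\mid\mathcal H_t]$. For large $t$ these equal $X_u$ and $Y_v$. Apply Jensen's inequality to each step from $t$ to $t+1$, using the first convex function for even $t$ and the second for odd $t$. Summing gives
\[
\E[X_u^rY_v]=\E[a_0b_0]\le4\E[X_uY_v]+41\sum_{t\text{ even}}\Ent(a_{t+1}\mid\mathcal H_t)+41\sum_{t\text{ odd}}\Ent(b_{t+1}\mid\mathcal H_t).
\]
For even $t$, apply (E2) to $Z=X_u^{r+t+2}$. It shows that the $t$-th term, summed over all neighbors $v$ of $u$, is at most $\Ent_{r+t}(X_u)-\Ent_{r+t+2}(X_u)$. These bounds telescope to at most $\Ent_r(X_u)$.

In the same way, for a fixed $v$ of type $j$, the odd terms summed over all neighbors of $v$ in the role of $u$ total at most $\Ent_{r+1}(Y_v)$. By symmetry, the $d_{ji}$ neighbors of type $i$ contribute equally. So the share of $u$ is at most $\Ent_{r+1}(Y_v)/d_{ji}$. Summing over $v\in N_J$ completes the proof.
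\end{proof}

We also need the fact that few neighbors can halve a conditional expectation.

\begin{lemma}\label{lem:drop}
For a local variable $X$, a node $u$ and $r\ge-1$,
\[
\sum_{v\in N(u)}\E\Big[X_u^r\cdot\one\big\{\E[X_u\mid\F_r(u)\vee\F_r(v)]<X_u^r/2\big\}\Big]\le7\Ent_r(X_u).
\]
\end{lemma}
\begin{proof}
We have $\Ent(Z\mid\F)=\E[Z'\varphi(Z/Z')]$, where $\varphi(y)=y\ln y-y+1$. This function is nonnegative, and it exceeds $1/7$ for $y\le1/2$. Apply this to each term of (E2), with $Z=X_u$ and $\mathcal G_v=\F_r(u)\vee\F_r(v)$.
\end{proof}

\subsection{Mass Takes Time to Build}
Lemma~\ref{lem:conflict}, applied to the indicators $I_v$ with $r=-1$ and $J=\{i\}$, gives $d_{ii}\rho_i^2\le82\rho_i\ln(1/\rho_i)$. Hence $\rho_i\le\Delta^{-1/3}<1/s$ for all $i$. Define the \emph{commitment time} of a node by
\[
\tau(v)=\min\{r\ge0:\ I_v^r\ge1/s\}.
\]
Every $v\in I$ has $\tau(v)\le k-2$. For $v$ of type $i$, let
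\[
g_{i,r}=D_i\cdot\Pr[v\in I,\ \tau(v)=r],\qquad\text{so that}\qquad D_i\rho_i=\sum_{r=0}^{k-2}g_{i,r}.
\]
In the next two proofs, $u$ is a node of type $i$, and
\[
X_v=I_v\one\{\tau(v)=r\},\qquad\alpha_v=X_v^r,\qquad x=\E X_u=g_{i,r}/D_i.
\]
By the definition of $\tau$, we have $X_v^{r-1}\le1/s$, while $\alpha_v$ is either $0$ or at least $1/s$. Consequently,
\begin{equation}\label{eq:late}
\Ent_r(X_u)=\E[\alpha_u\ln(1/\alpha_u)]\le x\ln s\le x\ell.
\end{equation}

\begin{lemma}\label{lem:same}
$g_{i,r}=O(\ell)$ for all $i$ and $r$.
\end{lemma}
\begin{proof}
We may assume $x\ge\Delta^{-2}$, so $\Ent(X_u)\le2sx$. Let $a_v=X_v^{r-1}$. All sums below run over the $d_{ii}$ neighbors $v$ of $u$ of type $i$.

Apply Lemma~\ref{lem:conflict} at radius $-1$, with both local variables equal to $(sa_v)$. Dividing by $s^2$ gives
\begin{equation}\label{eq:s1}
d_{ii}x^2\le4\sum\E[a_ua_v]+164x.
\end{equation}

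Next, let $\bar a_u$ and $\bar a_v$ be the expectations of $X_u$ and $X_v$ given $\F_{r-1}(u)\vee\F_{r-1}(v)$. This algebra is generated by exactly the labels that the radius-$r$ balls of $u$ and $v$ share. So $\alpha_u$ and $\alpha_v$ are conditionally independent given it, and $\E[\alpha_u\alpha_v]=\E[\bar a_u\bar a_v]$. As $a_u,a_v\le1/s$,
\[
a_ua_v\le4\bar a_u\bar a_v+\tfrac1s\,a_u\one\{\bar a_u<a_u/2\}+\tfrac1s\,a_v\one\{\bar a_v<a_v/2\}.
\]
Lemma~\ref{lem:drop} at radius $r-1$, and symmetry, now give
\begin{equation}\label{eq:s2}
\sum\E[a_ua_v]\le4\sum\E[\alpha_u\alpha_v]+28x.
\end{equation}

Similarly, with $\bar\alpha_u=\E[X_u\mid\F_r(u)\vee\F_r(v)]$, we have $\alpha_u\alpha_v\le2\bar\alpha_u\alpha_v+\alpha_u\one\{\bar\alpha_u<\alpha_u/2\}$. Also $\E[\bar\alpha_u\alpha_v]=\E[X_u\alpha_v]=\E[\alpha_uX_v]$, the last step by symmetry. Lemma~\ref{lem:drop} and~\eqref{eq:late} give
\begin{equation}\label{eq:s3}
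\sum\E[\alpha_u\alpha_v]\le2\sum\E[\alpha_uX_v]+7x\ell.
\end{equation}

Finally, $X_uX_v=0$ because $I$ is independent. Lemma~\ref{lem:conflict} at radius $r$ and~\eqref{eq:late} thus give $\sum\E[\alpha_uX_v]\le82x\ell$. Together with \eqref{eq:s1}--\eqref{eq:s3}, this yields $d_{ii}x=O(\ell)$. The lemma follows since $D_i\le2d_{ii}$.
\end{proof}

\begin{lemma}\label{lem:order}
If $g_{i,r}\ge1/k$, then $\displaystyle\sum_{j\le i-\ell}\ \sum_{r'\ge r+2}g_{j,r'}=O(\beta\ell)$.
\end{lemma}
\begin{proof}
Let $J=\{1,\dots,i-\ell\}$ and $Y_v=I_v\one\{\tau(v)\ge r+2\}$. Let $y_j$ be the mean of $Y_v$ for type $j$, and put $Q=\sum_{j\in J}d_{ij}y_j$. The sum in the statement equals $\beta Q$. Note that $x\ge1/(kD_i)\ge\Delta^{-2}$ and $Y_v^{r+1}\le1/s$. Also, $\E[\alpha_uY_v^{r+1}]=\E[\alpha_uY_v]$ for neighbors $v$ of $u$, since $\F_r(u)\subseteq\F_{r+1}(v)$.

Apply Lemma~\ref{lem:conflict} twice: at radius $-1$ to $(\alpha_v)$ and $(sY_v^{r+1})$, and at radius $r$ to $X$ and $Y$. We obtain
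\begin{align*}
xQ&\le4\sum_{v\in N_J}\E[\alpha_uY_v]+82x+41\sum_{j\in J}\frac{d_{ij}}{d_{ji}}\Ent(Y_{v_j}^{r+1}),\\
\sum_{v\in N_J}\E[\alpha_uY_v]&\le41x\ell+41\sum_{j\in J}\frac{d_{ij}}{d_{ji}}\Ent_{r+1}(Y_{v_j}).
\end{align*}
Combine these using (E1) and (E3). Since $d_{ij}/d_{ji}=2k/\beta\le k$,
\[
xQ\le O(x\ell)+656\,s\sum_{j\in J}\frac{d_{ij}y_j}{d_{ji}}+164k^2\Delta^{-4}.
\]
The last term is at most $x$. For $j\in J$, we have
\[
x\,d_{ji}\ge\frac{D_j}{2k^2D_i}\ge\frac{\beta^\ell}{2k^2}\ge1312\,s,
\]
because $k\le s$ and $\beta^\ell$ grows faster than every power of $s$. So the middle term is at most $xQ/2$, and $Q=O(\ell)$.
\end{proof}

\begin{lemma}\label{lem:total}
$\sum_iD_i\rho_i=O(k\beta)$.
\end{lemma}
\begin{proof}
We bound the sum of the array $(g_{i,r})$. Call an entry \emph{large} if it is at least $1/k$. The other entries total at most $k$.

Cut the array into $\ell\times\ell$ blocks, and group the blocks into $O(k/\ell)$ diagonals along which $i$ decreases and $r$ increases. On one diagonal, take the first block that contains a large entry $g_{i,r}$. By Lemma~\ref{lem:same}, this block and the next one total $O(\ell^3)=O(\beta\ell)$. Every entry $g_{j,r'}$ in a later block has $j\le i-\ell$ and $r'\ge r+2$, so these blocks total $O(\beta\ell)$ by Lemma~\ref{lem:order}. Summing over the diagonals proves the lemma.
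\end{proof}

\subsection{Too Little Mass to Dominate}
\begin{proof}[Proof of Proposition~\ref{prop:fail}]
Let $z$ have type $k$, and write $\rho_u=\E I_u$. Since $d_{kk}=D_{k-1}/\beta$, Lemmas~\ref{lem:indist} and~\ref{lem:total} show that
\[
H:=\sum_{u\in N(z)}\rho_u=\frac1\beta\sum_{j\le k-1}D_j\rho_j=O(k)=o(\ln\Delta).
\]
It remains to show that the neighbors of $z$ behave almost independently. Let
\[
\Pi_r=\E\prod_{u\in N(z)}(1-I_u^r).
\]
Then $\Pi_{-1}=\prod_u(1-\rho_u)\ge e^{-2H}=\Delta^{-o(1)}$. For $r\ge k-2$, $\Pi_r$ is the probability that $z$ has no neighbor in $I$.

Fix $r\ge0$. Given $\F_r(z)$, the variables $I_u^{r+1}$ are independent, with means $m_u=\E[I_u\mid\F_r(z)]$. Therefore $\Pi_{r+1}=\E\prod_u(1-m_u)$, and
\[
|\Pi_{r+1}-\Pi_{r-1}|\le\sum_{u\in N(z)}\E|m_u-I_u^{r-1}|.
\]
Each $u\in N(z)$ has at least $\sqrt\Delta$ neighbors of type $k$. By (E2) and symmetry, $\Ent(m_u\mid\F_{r-1}(u))\le\Ent(I_u)/\sqrt\Delta$. Pinsker's inequality and (E3) then give
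\[
\E|m_u-I_u^{r-1}|\le\sqrt{2\rho_u\Ent(m_u\mid\F_{r-1}(u))}\le\sqrt{8s}\,(\rho_u+\Delta^{-4})\,\Delta^{-1/4}.
\]
Summing over $u$ and over the even $r\le k$, the total change in $\Pi$ is at most $k\sqrt{8s}\,(H+1)\Delta^{-1/4}\le\Delta^{-1/5}$. Finally, $\Pr[z\in I]\le\Delta^{-1/3}$. The probability in question is thus at least $\Delta^{-o(1)}-\Delta^{-1/5}-\Delta^{-1/3}\ge\Delta^{-1/10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Replacing $\Delta$ by $\min\{\Delta,2^{\sqrt{\log n\cdot\tl n}}\}$ changes the claimed bound by at most a constant factor and ensures that $\Delta^{k+1}\le n$. It now suffices to rule out algorithms with $t\le k-4$ rounds.

Let the label of a node consist of its random bits and a uniformly random identifier. The output of a node is a function of its labeled ball of radius $t+1$; if identifiers collide in that ball, let the node be unselected. Let $I$ consist of the selected nodes with no selected neighbor. This is an independent set determined at radius $t+2\le k-2$, so Proposition~\ref{prop:fail} applies. The event in that proposition depends only on the ball of radius $k-1$ around the node $z$ of type $k$. This ball has at most $2\Delta^{k-1}$ nodes.

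Take $\Delta$ disjoint copies of the ball. Chain them together by edges between nodes at depth $k-1$, and attach a path at one more such node, to get an $n$-node tree of maximum degree at most $\Delta$. The events at the $\Delta$ centers are independent, and each has probability at least $\Delta^{-1/10}$. So with probability $1-o(1)$, all identifiers are distinct and one of the events occurs. In that case the output is not an MIS, since otherwise it would equal $I$ and dominate every center. Hence some fixed assignment of distinct identifiers makes the algorithm fail with probability greater than $1/2$.
\end{proof}

\section{Concluding Remarks}
We showed that the leading term in the complexity of MIS is $\Theta(\log\Delta/\tl\Delta+\log\kappa)$ for all $\kappa\le\Delta\le2^{\sqrt{\log n}}$, up to an additive $\poly(\log\log n)$, and that the complexity on trees is $\Theta(\sqrt{\log n/\tl n})$.

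We have not determined the complexity of MIS on general graphs as a function of $n$ alone. It remains between $\Omega(\log n/\log\log n)$~\cite{KS26} and $O(\log n)$. By (C1), instances that need $\Omega(\log n)$ rounds, if they exist, must have codegree $n^{\Omega(1)}$. It also remains open whether Theorem~\ref{thm:upper} can be achieved with $O(\log n)$-bit messages.

\end{document}
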